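# Tensor extensions of representations of arbitrary C\*-algebras, and a similarity theorem on Banach lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kriegler and Le Merdy proved two tensor extension theorems for representations of $C(K)$ on Banach spaces. We extend the first to all C\*-algebras and all Banach spaces. We extend the second, automatic matricial $R$-boundedness, to all C\*-algebras acting on subspaces of Banach lattices of finite cotype. This was previously known for nuclear algebras and, by the recent solution of Kadison's similarity problem, for Hilbert spaces. Consequently every bounded unital representation of a C\*-algebra on $L^p$ is, after a change of density, similar to a $*$-representation on $L^2$.

## 1. Introduction

A *representation* of a C\*-algebra $A$ on a complex Banach space $X$ is a bounded homomorphism $u:A\to B(X)$. Put $\|(x_j)\|_{\rm Rad}=(\mathbb E\|\sum\epsilon_jx_j\|^2)^{1/2}$, where the $\epsilon_j$ are independent random signs.

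The $R$-bound $R(\mathcal T)$ of $\mathcal T\subset B(X)$ is the least $C$ such that $\|(T_jx_j)\|_{\rm Rad}\le C\|(x_j)\|_{\rm Rad}$ for all $T_j\in\mathcal T$ and $x_j\in X$. The map $u$ is *matricially $R$-bounded* if
$$\Big\|\Big(\sum_j u(a_{ij})x_j\Big)_i\Big\|_{\rm Rad}\le C\,\|[a_{ij}]\|_{M_h(A)}\,\|(x_j)\|_{\rm Rad}$$
with $C$ independent of $h$. On Hilbert space this is complete boundedness.

### Previous results

1. Kriegler and Le Merdy [KL, Theorem 2.6] proved that, for $A=C(K)$, any $X$, and operators $b_k$ commuting with $u(A)$,
$$\Big\|\sum_k u(f_k)b_k\Big\|\le\|u\|^2R\Big(\Big\{\sum_kf_k(t)b_k:t\in K\Big\}\Big).\tag{1}$$
2. Strengthening [PR], they showed that representations of $C(K)$ on spaces with Pisier's property $(\alpha)$ are matricially $R$-bounded. They deduced a change of density theorem on $L^p$ [KL, Propositions 4.4 and 5.1].
3. Ricard extended matricial $R$-boundedness on these spaces to **nuclear** C\*-algebras; see Le Merdy [L, Theorem 5.1].
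4. For arbitrary $A$ on **Hilbert space**, automatic complete boundedness is equivalent to Kadison's similarity conjecture [H]. This was proved in a 2026 preprint of OpenAI [O].

### New results

**Theorem A.** *Let $u$ be a representation of any C\*-algebra $A$ on any Banach space. If $a_1,\dots,a_n\in A$ are positive and $T_1,\dots,T_n$ commute with $u(A)$, then*
$$\Big\|\sum_i u(a_i)T_i\Big\|\le 2^{22}\,\|u\|^2\,\Big\|\sum_i a_i\Big\|\,R(\{T_1,\dots,T_n\}).$$

Up to the absolute constant, this contains (1). Indeed, approximate the $f_k$ by $\sum_if_k(t_i)a_i$, where $(a_i)$ is a partition of unity, and take $T_i=\sum_kf_k(t_i)b_k$.

Our main result is the following.

**Theorem B.** *Let $X$ be a closed subspace of a Banach lattice $E$ of finite cotype. Every representation $u$ of every C\*-algebra $A$ on $X$ is matricially $R$-bounded. More precisely,*
$$\Big\|\Big(\sum_i\Big|\sum_ju(a_{ij})x_j\Big|^2\Big)^{1/2}\Big\|_E\le C_E\,\|u\|^{61}\,\|[a_{ij}]\|_{M_h(A)}\,\Big\|\Big(\sum_j|x_j|^2\Big)^{1/2}\Big\|_E .$$

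**Corollary C.** *Let $1\le p<\infty$, let $\mu$ be $\sigma$-finite, and let $u$ be a unital representation of a unital C\*-algebra on $L^p(\mu)$. There is a probability density $g>0$ such that $a\mapsto g^{-1/p}u(a)g^{1/p}$ induces a bounded representation on $L^2(g\,d\mu)$, similar to a $*$-representation.*

To my knowledge, even ordinary $R$-boundedness was not known for general $A$ on $L^p$. Theorem B contains the similarity theorem of [O], which we do not use. The exponent is not optimized. The spaces in Theorem B have property $(\alpha)$; we do not settle the case of a general space with $(\alpha)$.

### Method

The essential case is a II$_1$ factor, where matrices with small support are easy to control. We average the square function along a random walk on the unitary group, in the spirit of noncommutative Poisson boundaries [DP]. We then form a Gaussian sum of words of many different lengths. Polynomials in this sum act on the averaged square function as in a free product, *pointwise in the lattice* and up to negligible errors (Proposition 5).

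In that free product, a small spectral projection of a product of two free symmetries detects the full matrix norm. This last step and the use of Popa's independence theorem have counterparts in [O]. The argument there proceeds through derivations and Kirchberg's theorem, which are Hilbert space tools.

## 2. Proof of Theorem A

The map $a\mapsto u(a)^{**}$ extends to a weak\* continuous homomorphism $\tilde u:A^{**}\to B(X^{**})$ of norm $\|u\|$. Its range commutes with the $T_i^{**}$, and $R(\{T_i^{**}\})=R(\{T_i\})$. See [KL, Lemmas 2.3, 2.4 and the proof of Theorem 2.6]; those arguments do not use commutativity.

Let $M$ be the finite or the properly infinite summand of $A^{**}$. Put $D=\|u\|^2R(\{T_i\})$ and $S(a)=\|\sum\tilde u(a_i)T_i^{**}\|$ for $a\in M^n$. Let $\Gamma<\infty$ be the supremum of $S(a)$ over positive tuples with $\sum a_i\le1$.

Let $(\beta_j)$ be a family in $M$ indexed by a finite set $J_1\sqcup\dots\sqcup J_n$. Write $i(j)=i$ for $j\in J_i$, and $\beta_\epsilon=\sum\epsilon_j\beta_j$. The identity
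$$\sum_j\tilde u(\beta_j^*\beta_j)T_{i(j)}^{**}x=\mathbb E\Big[\tilde u(\beta_\epsilon^*)\sum_j\epsilon_jT^{**}_{i(j)}\tilde u(\beta_j)x\Big]$$
gives, as in [KL],
$$S\Big(\big(\textstyle\sum_{j\in J_i}\beta_j^*\beta_j\big)_i\Big)\le D\max_\epsilon\|\beta_\epsilon\|^2.\tag{2}$$
If $M$ is properly infinite, take $\beta_i=v_ia_i^{1/2}$, where the $v_i$ are isometries with orthogonal ranges. This gives $\Gamma\le D$.

Suppose $M$ is finite, with centre-valued trace $\mathrm T$. We use a truncation argument in the style of [HM]. For random families $\beta,\beta'$, polarization and rescaling give
$$S\Big(\big(\mathbb E\textstyle\sum_{j\in J_i}\beta_j'^*\beta_j\big)_i\Big)\le4\Gamma\,\big\|\mathbb E\sum\beta_j^*\beta_j\big\|^{1/2}\big\|\mathbb E\sum\beta_j'^*\beta'_j\big\|^{1/2}.\tag{3}$$

By spectral approximation from below, it suffices to consider $a_i=\lambda\sum_{j\in J_i}q_j$, with projections $q_j$, $0<\lambda\le1$ and $\sum a_i\le1$. Let $\delta_j$ be independent $\{0,1\}$-valued variables of mean $\lambda$, and put $Q=\sum\delta_jq_j$. Independence gives
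$$\mathbb EQ\le1,\qquad \mathbb EQ^2\le2,\qquad \mathbb E[Q\,\mathrm T(Q)]\le2.$$
Set $t=2^{10}$, $z=1_{[0,t]}(\mathrm T(Q))$ and $e=z\,1_{[0,t]}(Q)$. Then $\mathbb E[(1-e)Q]\le4/t$.

Since $\sum\mathrm T(\delta_jq_jz)\le t$, there are partial isometries $v_j\in M_{t,1}(M)$ with orthogonal ranges and $v_j^*v_j=\delta_jq_jz$. They satisfy $\|\sum\epsilon_jv_je\|^2=\|eQe\|\le t$. Applying (2) to each of the $t$ coordinates of $(v_je)_j$ gives
$$S\Big(\big(\textstyle\sum_{j\in J_i}\delta_j\,eq_je\big)_i\Big)\le t^2D.$$
Finally, $q_j-eq_je=q_j(1-e)+(1-e)q_je$. By (3), each of these two terms contributes at most $8t^{-1/2}\Gamma$ to $S(a)$. Hence $\Gamma\le t^2D+\Gamma/2$, so $\Gamma\le2^{21}D$. Adding the two summands proves the theorem. ∎

## 3. Reduction of Theorem B to factors

Since $E$ has finite cotype, it is $q$-concave for some $2<q<\infty$ [LT, §1.f]. That is,
$$\Big(\sum\|f_i\|^q\Big)^{1/q}\le c\,\Big\|\Big(\sum|f_i|^q\Big)^{1/q}\Big\|.$$
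In this section $C$ depends only on $q$ and $c$, which are preserved under ultrapowers.

For a finite family $\xi=(x_j)$ in $X$, put $|\xi|=(\sum|x_j|^2)^{1/2}$ and $\|\xi\|=\|\,|\xi|\,\|_E$. A family of families is regarded as one family. We write $a\xi$ for the action through $u$ of an element, or of a matrix, on $\xi$. Principal ideals of $E$ are lattices $C(\Omega)$, so we may argue pointwise [LT, §§1.b, 1.d].

Suppose a random family $\zeta$ depends linearly on random signs, or on a Haar distributed unitary of a finite dimensional C\*-algebra. Then
$$\mathbb E\|\zeta\|\approx\big\|(\mathbb E|\zeta|^2)^{1/2}\big\|_E,\tag{4}$$
with constants depending only on $q,c$. Indeed, $\|\mathbb E|\zeta|\|\le\mathbb E\|\zeta\|\le c\|(\mathbb E|\zeta|^q)^{1/q}\|$. Pointwise, these moments are equivalent by Khintchine's inequality and its version for products of unitary groups [FR].

In particular $\|\xi\|\approx\|\xi\|_{\rm Rad}$, and $\|(Tx_j)\|\le C\|T\|\|(x_j)\|$ for $T\in B(X)$.

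The first lemma is a special case of Ricard's theorem.

**Lemma 1.** *If $B$ is finite dimensional and $u:B\to B(X)$ is a unital representation, then $\|a\xi\|\le C\|u\|^2\|a\|\|\xi\|$ for all $a\in M_h(B)$.*

*Proof.* Let $U$ be Haar distributed on the unitary group of $B$, and put $\sigma(\xi)=(\mathbb E|U\xi|^2)^{1/2}$. At each point, the underlying inner product is invariant under the unitaries of $B$. So $B$ acts by a $*$-representation, and $\sigma(a\xi)\le\|a\|\sigma(\xi)$. By (4), $\|\sigma(\xi)\|$ and $\|\xi\|$ agree up to a factor $C\|u\|$. ∎

Call a unital representation of a von Neumann algebra *continuous* if $\|u(a_\iota)x\|\to0$ for every $x$ and every bounded $\sigma$-strong\* null net $(a_\iota)$. If there is a faithful normal tracial state $\tau$, these are the bounded nets with $\|a_\iota\|_2\to0$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

**Lemma 2.** *A continuous representation of $(M,\tau)$ on $X\subset E$ extends, with the same norm, to a continuous representation of the tracial ultrapower $M^{\mathcal U}$ on a space $X_1$ with $X\subset X_1\subset E^{\mathcal U}$.*

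*Proof.* Let $X_1$ be the closed span of the classes $(u(a_i)x)_i$, where $x\in X$ and $(a_i)\in\ell^\infty(M)$. The algebra $\ell^\infty(M)$ acts on $X_1$ with norm at most $\|u\|$.

We have $\|b_ia_i\|_2\le\|b_i\|_2\|a_i\|$. By continuity of $u$ at $x$, a contractive sequence $(b_i)$ with $\lim_{\mathcal U}\|b_i\|_2$ small therefore sends $(u(a_i)x)_i$ to a small vector. Thus the action factors through $M^{\mathcal U}$ and is continuous. ∎

We use the following case of **Popa's theorem** [P, Theorem 0.1(a)]: *if $M$ is a II$_1$ factor and $B\subset M^{\mathcal U}$ has separable predual, then $M^{\mathcal U}$ contains a Haar unitary free from $B$.*

**Lemma 3.** *Let $M$ be an ultrapower of a II$_1$ factor, and let $u$ be a unital representation of $M$ on $X$. There is $\kappa\le C\|u\|^5$ such that, whenever $\sum a_k^*a_k\le1$,*
$$\|(a_k\xi)_k\|\le\kappa\|\xi\|,\qquad\Big\|\sum_k a_k^*\xi_k\Big\|\le\kappa\|(\xi_k)_k\|.$$
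*Consequently, if the support of $b\in M_h(M)$ has normalized trace at most $1/h$, then $\|b\xi\|\le\kappa^2\|b\|\|\xi\|$.*

*Proof.* Take free Haar unitaries $W_1,W_2$, free from $B=W^*(a_k:k)$. The elements $v_k=W_1^kW_2^k$, $k\ge1$, freely generate a free group $F$. Approximate $W_1$ and $W_2$ in norm by unitaries with finite spectrum, and apply Lemma 1 to diagonal matrices. This shows that $\|(v_k\xi_k)_k\|$ and $\|(\xi_k)_k\|$ agree up to a factor $C\|u\|^4$.

Next we use the argument of [HP]. In $L^2(B*L(F))$, let $P_k^\pm$ project onto the reduced words beginning with $v_k^{\pm1}$. Then $v_k=P_k^+v_k+v_kP_k^-$, and $P_k^-bP_l^-=\delta_{kl}\tau(b)P_k^-$ for $b\in B$. So $\beta_\epsilon=\sum\epsilon_kv_ka_k$ satisfies
$$\|\beta_\epsilon\|\le\Big\|\sum a_k^*a_k\Big\|^{1/2}+\Big(\sum\tau(a_ka_k^*)\Big)^{1/2}\le2 .$$
By (4), $\|(a_k\xi)_k\|\le C\|u\|^4\,\mathbb E\|\beta_\epsilon\xi\|\le C\|u\|^5\|\xi\|$. The second inequality follows in the same way from
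$$\sum a_k^*\xi_k=\mathbb E\Big[\beta_\epsilon^*\sum\epsilon_kv_k\xi_k\Big].$$

For the last assertion, choose a partial isometry $v$ carrying the left support of $b$ under $e_{11}$. Then $b=v^*(vb)$ is a column times a row. ∎

Sections 4 and 5 prove the following.

**Proposition 4.** *If $u$ is a continuous representation of a II$_1$ factor $M$ on $X$, then $\|a\xi\|\le C\|u\|^{30}\|a\|\|\xi\|$ for all $h$, $a\in M_h(M)$ and $\xi\in X^h$.*

**Proof of Theorem B, given Proposition 4.** Since $X$ does not contain $c_0$, each map $a\mapsto u(a)x$ is weakly compact [ADG]. Hence $\tilde u(A^{**})$ preserves $X$. Bounded $\sigma$-strong\* null nets converge uniformly on weakly compact subsets of the predual [A]. Thus $\tilde u$ is continuous on $\tilde u(1)X$.

At the cost of a factor $C\|u\|$, we may treat separately the finite type I, properly infinite, and type II$_1$ summands $M$ of $A^{**}$. Each acts unitally on a subspace of $X$. Note that a nonzero representation has $\|u\|\ge1$.

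*Finite type I.* Here $M$ is generated by an increasing net of finite dimensional subalgebras. Use Lemma 1, Kaplansky's density theorem and continuity.

*Properly infinite.* Choose isometries $v_1,\dots,v_h$ with $\sum v_kv_k^*=1$, and let $r$ be the row $(v_1,\dots,v_h)$. We have $v_k=(v_kv_1^*)v_1$, and the $v_kv_l^*$ are matrix units. By Lemma 1, $r$ and $r^*$ act with norm at most $C\|u\|^3$. Now write $a=r^*(rar^*)r$, where $rar^*\in M$.

*Type II$_1$.* By the Russo–Dye theorem it suffices to treat a unitary $a\in M_h(M)$, with $h\ge2$. The supports of normal traces increase to $1$, so by continuity we may assume $M$ has a faithful normal tracial state. Replace $M$ by the algebra generated by the entries of $a$ and a unital copy of the hyperfinite II$_1$ factor. It is then a direct integral of II$_1$ factors with separable preduals.

We claim that there is $W\in M_h(M^{\mathcal U})$ such that each of $W$ and $Wa$ is a Haar unitary free from the scalar matrices $M_h$. This amounts to countably many moment conditions, whose prescribed values do not depend on the fibre.

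In the ultrapower of a fibre, any Haar unitary free from $M_h$ and $a$ satisfies these conditions. By Popa's theorem, the first $i$ conditions can therefore be met within $1/i$ in each fibre. Choose the solutions measurably, by taking the first suitable member of a fibrewise dense sequence of unitaries. The resulting sequence defines $W$.

Each of $W$ and $Wa$ generates, together with $M_h$, a copy of the II$_1$ factor $M_h*L(\mathbb Z)$. Such a copy has the form $M_h(M_0)$ for a II$_1$ factor $M_0\subset M^{\mathcal U}$. By Lemma 2 and Proposition 4, $a=W^*(Wa)$ acts with norm at most $C\|u\|^{60}$. ∎

## 4. Gaussian sums of words

### 4.1 Setting and statement

Let $(N,\tau)$ be a tracial von Neumann algebra. Let $\mathcal S$ be a family of $n$ unitaries of $N$ that contains $1$ and is closed under adjoints, with multiplicities. For a word $w$ in the alphabet $\mathcal S$, let $y_w$ be $n^{-|w|/2}$ times the product of its letters.

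Let $\mathcal A$ be the $*$-algebra spanned by the $y_w$, and put $\Phi(b)=\sum_{|w|=1}y_w^*by_w$. Assume that, for some $0<\rho<1$, all $b\in\mathcal A$ and all scalars $c_w$,
$$\|\Phi^t(b)-\tau(b)1\|_2\le\rho^t\|b\|_2,\tag{G1}$$
$$\Big\|\sum_{|w|=t}c_wy_w\Big\|_2^2\le\rho^t\sum|c_w|^2.\tag{G2}$$
By duality, (G2) also gives $\sum_{|w|=t}|\tau(y_wb)|^2\le\rho^t\|b\|_2^2$. Fix a selfadjoint unitary $V\in\operatorname{span}\mathcal S$ with $\tau(V)=0$.

A *stationary module* is a Hilbert space $\mathcal K$ with a unital action of $\mathcal A$, **not assumed to preserve adjoints**, such that $\sum_{|w|=1}\|y_wx\|^2=\|x\|^2$. Then, for every $t$,
$$\sum_{|w|=t}\langle y_wx,y_wx'\rangle=\langle x,x'\rangle.\tag{5}$$
Each element of $\mathcal A$ acts with norm bounded independently of $\mathcal K$. Constants in this section never depend on $\mathcal K$ or on the parameter $m\to\infty$.

A *column* is a finite family $d=(d_\beta)$ in $\mathcal A$. Put
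$$\|d\|^2=\Big\|\sum d_\beta^*d_\beta\Big\|_N,\qquad\|d\|_2^2=\sum\|d_\beta\|_2^2,\qquad\|dx\|^2=\sum\|d_\beta x\|^2.$$
A sequence of columns $d^{(m)}$ is *null* if $\sup_m\|d^{(m)}\|<\infty$ and $\|d^{(m)}\|_2\to0$.

A quantity $R_m(x)$ is *negligible* if, for each $\delta>0$, there is a null sequence such that
$$|R_m(x)|\le\delta\|x\|^2+\|d^{(m)}x\|^2$$
for every $m$, every stationary module and every vector $x$ in it. Linear combinations of negligible quantities are negligible. So are $o(1)\|x\|^2$ and, when $R_m$ is negligible, $\|x\|\,|R_m(x)|^{1/2}$.

**The random element.** The family $(m^{-1/2}y_w)_{m\le|w|<2m}$ is closed under adjoints. A unitary change of basis turns it into a family of selfadjoint elements $(\theta_\alpha)$. For every sesquilinear map $B$,
$$\sum_\alpha B(\theta_\alpha,\theta_\alpha)=\frac1m\sum_{\ell=m}^{2m-1}\sum_{|w|=\ell}B(y_w,y_w).\tag{6}$$
In particular $\sum\theta_\alpha^2=1$ and $\sum\|\theta_\alpha x\|^2=\|x\|^2$. With independent standard real Gaussians $\gamma_\alpha$, put
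$$s_m=\sum_\alpha\gamma_\alpha\theta_\alpha .$$

**The model.** Let $\mathcal P$ be the tracial $*$-algebra generated by a standard semicircular element $s$ and a trace-zero symmetry, again denoted $V$, free from $s$. It is the algebraic free product of $\mathbb C[s]$ and $\mathbb C[\mathbb Z_2]$. So substituting $s_m$ for $s$ defines a random $*$-homomorphism $P\mapsto P_m$ from $\mathcal P$ to $\mathcal A$.

Let $\mathcal P_0$ be the span of $1$ and the reduced words whose rightmost letter is a centred polynomial in $s$. Then $\mathcal P=\mathcal P_0\oplus\mathcal P_0V$, orthogonally in $L^2$.

**Proposition 5.** *For $P\in\mathcal P_0$ and $2\le q<\infty$, the quantity*
$$\Big(\mathbb E\,\big|\,\|P_mx\|-\|P\|_2\|x\|\,\big|^q\Big)^{2/q}$$
*is negligible.*

For $z=(z_k,\dots,z_1)\in\{1,V\}^k$ and a multi-index $\alpha$, write
$$\theta^z_\alpha=z_k\theta_{\alpha_k}\cdots z_1\theta_{\alpha_1}.$$
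We have $\sum(\theta^z_\alpha)^*\theta_\alpha^z=\sum\theta^z_\alpha(\theta_\alpha^z)^*=1$. Thus $(d^{(m)}_\beta\theta_\alpha^z)_{\beta,\alpha}$ is null whenever $d^{(m)}$ is. Also $\sum\|\theta^z_\alpha x\|^2\le C\|x\|^2$. Hence
$$R_m(x)\text{ negligible}\ \Longrightarrow\ \sum_\alpha|R_m(\theta^z_\alpha x)|\text{ negligible}.\tag{7}$$

### 4.2 Means

**Lemma 6.** *(a) For $b,b'\in\mathcal A$ there is a null sequence such that*
$$\Big|\sum_\alpha\langle b\theta_\alpha x,b'\theta_\alpha x'\rangle-\tau(b'^*b)\langle x,x'\rangle\Big|\le\|d^{(m)}x\|\,\|x'\|.$$

*(b) For $z,z'\in\{1,V\}^k$ and a permutation $\pi$, put $Q_\pi(x)=\sum_\alpha\langle\theta^z_{\alpha\circ\pi}x,\theta^{z'}_\alpha x\rangle$. Then $Q_{\rm id}(x)-\delta_{zz'}\|x\|^2$ is negligible, and so is $Q_\pi(x)$ for $\pi\ne{\rm id}$.*

*Proof.* (a) Since $1\in\mathcal S$, we may assume by linearity that $b=y_i$ and $b'=y_{i'}$, for words $i,i'$ of the same length $r$. Put $\lambda=\tau(b'^*b)$ and $T=2m+r$.

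For $m\le\ell<2m$, define a column $D^\ell$ indexed by the words $v$ of length $T$. Set $D^\ell_v=y_{w_0iw_1}$ if $v=w_0i'w_1$ with $|w_1|=\ell$, and $D^\ell_v=0$ otherwise. Then $\|D^\ell\|\le1$.

Let $D$ be the average of the $D^\ell$, and let $Y=(y_v)_{|v|=T}$. By (5) and (6), the expression to be estimated is
$$\sum_v\langle(D_v-\lambda y_v)x,\,y_vx'\rangle .$$
It suffices to show that $\|D-\lambda Y\|_2\to0$. Summing over the free letters gives $\langle D^\ell,Y\rangle_2=\lambda$. For $\ell'\ge\ell+r$ it gives, with (G1),
$$\langle D^\ell,D^{\ell'}\rangle_2=\tau\big(b'^*\,\Phi^{\ell'-\ell-r}(b^*b')\,b\big)=|\lambda|^2+O(\rho^{\ell'-\ell-r}).$$
Thus $\|D-\lambda Y\|_2^2=O(1/m)$.

(b) For $\pi={\rm id}$, apply (a) successively to $\alpha_k,\dots,\alpha_1$. The errors are negligible by Cauchy–Schwarz and (7), and $\prod_j\tau(z_j'^*z_j)=\delta_{zz'}$.

Let $\pi\ne{\rm id}$. By linearity, replace $z_j,z'_j$ by $y_{i_j},y_{i'_j}$ for letters $i_j,i'_j$. Put $T=2km$. For an integer vector $\ell\in[m,2m)^k$ and $|v|=T$, set
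$$D^\ell_v=y_{w_0\,i_kw_{\pi(k)}\cdots\, i_1w_{\pi(1)}}\quad\text{if}\quad v=w_0\,i'_kw_k\cdots i'_1w_1,\quad |w_j|=\ell_j\ \ (j\ge1),$$
and $D_v^\ell=0$ otherwise. Again $\|D^\ell\|\le1$, and the average $D$ satisfies $Q_\pi(x)=\sum_v\langle D_vx,y_vx\rangle$. We show that $\|D\|_2\to0$.

Choose $1\le j<k$ such that the rearrangement reverses the order of $w_{j+1}$ and $w_j$. Let $\ell,\ell'$ be independent and uniform, and let $L=\lfloor\sqrt m\rfloor$. Let $t$ be the position in $v$ of the separator $i'_j$ for the cut $\ell$.

Outside an event of probability at most $k(2L+1)/m$, no separator of the cut $\ell'$ is within distance $L$ of $t$. In that case, consider the two intervals of $L$ positions on either side of $t$. Both rearrangements move them rigidly. The rearrangement for $\ell$ reverses their order, and the one for $\ell'$ does not.

Fix all letters outside these two intervals. The corresponding contribution to $\langle D^\ell,D^{\ell'}\rangle_2$ is either zero or of the form
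$$n^{-(T-2L)}\ \mathbb E\,\tau(c_0\,g^*c_1\,g'^*c_2\,g\,c_3\,g').$$
Here the $c_i\in\mathcal A$ are fixed unitaries, and $g,g'$ are independent products of $L$ uniformly random letters. Average first over $g$. By (G1) and (G2), the expectation has modulus at most
$$\mathbb E\|\Phi^L(c_1g'^*c_2)\|_2\le\rho^L+\mathbb E|\tau(c_1g'^*c_2)|\le2\rho^{L/2}.$$
Therefore $\|D\|_2^2\le k(2L+1)/m+2\rho^{L/2}\to0$. ∎

### 4.3 Delocalization

**Lemma 7.** *The quantity $\sigma_m(x)=\sup_{\|\zeta\|=1}\sum_\alpha|\langle\theta_\alpha x,\zeta\rangle|^2$ is negligible.*

*Proof.* We adapt the proof of Khintchine's recurrence theorem. Let $\|x\|=\|\zeta\|=1$, put $\sigma=\sum|\langle\theta_\alpha x,\zeta\rangle|^2$, and fix $L\in\mathbb N$.

Prefixing words of length $t$ shifts the range of lengths in (6) by $t$. So for every contraction $B$ on $\mathcal K$ and every $t\le L$,
$$\Big|\sum_{\alpha,\,|w|=t}\|By_w\theta_\alpha x\|^2-\sum_\alpha\|B\theta_\alpha x\|^2\Big|\le L/m.\tag{8}$$

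Define $\mathcal K$-valued $\ell^2$ vectors $f,f_1,\dots,f_L$, indexed by pairs $(\alpha,v)$ with $|v|=L$, by
$$f(\alpha,v)=y_v\theta_\alpha x,\qquad f_t(\alpha,w'w)=\langle y_w\theta_\alpha x,\zeta\rangle\,y_{w'}\zeta\quad(|w|=t).$$
By (5) and (8), $\|f\|=1$, $\|f_t\|\le1$ and $\langle f,f_t\rangle\ge\sigma-L/m$.

Put $b_r=\sum_{|w|=r}\overline{\langle y_w\zeta,\zeta\rangle}\,y_w$. Its coefficients have $\ell^2$ norm at most one. So $b_r$ acts contractively on $\mathcal K$, and $\|b_r\|_2^2\le\rho^r$ by (G2). Using (5) again,
$$\langle f_t,f_{t+r}\rangle=\sum_{\alpha,\,|w|=t}\langle y_w\theta_\alpha x,\zeta\rangle\,\overline{\langle b_ry_w\theta_\alpha x,\zeta\rangle}.$$

Apply Lemma 6(a) to the finitely many pairs of words of length at most $L$. This gives a negligible $R_m(x)\ge0$, independent of $\zeta$, with $\sum_\alpha\|b_r\theta_\alpha x\|^2\le\rho^r+R_m(x)$ for $r\le L$. By Cauchy–Schwarz and (8),
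$$|\langle f_t,f_{t+r}\rangle|^2\le\rho^r+R_m(x)+L/m.$$
Consequently
$$\sigma-\frac Lm\le\Big\|\frac1L\sum_tf_t\Big\|\le\frac{C_\rho}{\sqrt L}+\Big(R_m(x)+\frac Lm\Big)^{1/4}.$$
Take $L$ large and use $a^{1/4}\le\delta+\delta^{-3}a$ for $a\ge0$. Homogeneity removes the assumption $\|x\|=1$. ∎

### 4.4 Concentration

We use three standard facts about Gaussian polynomials [J, Chapters 3 and 5].

- A product of two Wick monomials is the sum of its contractions over all partial matchings.
- A Wick sum of order $k$ with Hilbert space coefficients has $L^2$ norm at most $\sqrt{k!}$ times the $\ell^2$ norm of its coefficients.
- On polynomials of bounded degree, all $L^r$ norms with $1\le r<\infty$ are equivalent, uniformly in the number of variables.

Put $F_z=\sum_\alpha{:}\gamma_{\alpha_k}\cdots\gamma_{\alpha_1}{:}\,\theta_\alpha^z$, with $F_\emptyset=1$.

**Lemma 8.** *For all $z,z'$, possibly of different lengths, $\mathbb E\big|\langle F_zx,F_{z'}x\rangle-\delta_{zz'}\|x\|^2\big|$ is negligible.*

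*Proof.* Expand the inner product by the product formula. Complete matchings give the terms $Q_\pi(x)$ of Lemma 6(b). Every other matching gives a Wick sum. We must show that the $\ell^2$ norm of its coefficient array $G$ is negligible.

By symmetry, assume that some position on the $z$ side is unmatched, and let $j$ be the largest one. Let $J$ be the set of matched positions below $j$. Let $\alpha'$ denote the unmatched indices on the $z'$ side. For $\beta=(\alpha_{j-1},\dots,\alpha_1)$, put $x_\beta=\theta_\beta^{(z_{j-1},\dots,z_1)}x$.

Move $z_k\theta_{\alpha_k}\cdots\theta_{\alpha_{j+1}}z_j$ across the inner product, using Hilbert space adjoints in $\mathcal K$. Then sum over $\alpha_{j+1},\dots,\alpha_k$, all of which are matched. The entries of $G$ take the form
$$\sum_{\alpha_J}\langle\theta_{\alpha_j}x_\beta,\zeta_{\alpha_J,\alpha'}\rangle,\qquad\text{where}\quad\sum_{\alpha_J,\alpha'}\|\zeta_{\alpha_J,\alpha'}\|^2\le C\|x\|^2.$$
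Their $\ell^2$ norm in the variable $\alpha_j$ is at most $\sum_{\alpha_J}\sigma_m(x_\beta)^{1/2}\|\zeta_{\alpha_J,\alpha'}\|$. Apply Cauchy–Schwarz and sum over the remaining indices:
$$\|G\|_{\ell^2}^2\le C\|x\|^2\sum_\beta\sigma_m(x_\beta).$$
Lemma 7 and (7) finish the proof. ∎

**Proof of Proposition 5.** For $z=(z_k,\dots,z_1)$ put $z^-=(z_{k-1},\dots,z_1)$. Define $H_z\in\mathcal P$ by $H_\emptyset=1$ and
$$H_{(z_{k+1},z)}=z_{k+1}\big(sH_z-\tau(z_k)H_{z^-}\big),$$
omitting the last term when $k=0$. By the Chebyshev recursion, the $H_z$ with $z\neq\emptyset$ are the alternating products of $V$ and nonconstant orthonormal polynomials in $s$ that end with such a polynomial. So the $H_z$ form an orthonormal basis of $\mathcal P_0$.

Call a sequence $Z_m$ of $\mathcal A$-valued Gaussian polynomials of bounded degree an *error* if
$$\sup_m\|\mathbb EZ_m^*Z_m\|<\infty\qquad\text{and}\qquad\mathbb E\|Z_m\|_2^2\to0.$$
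A Wick sum whose coefficient column is null is an error. Conversely, expanding an error in orthonormal polynomials gives $\mathbb E\|Z_mx\|^2=\|d^{(m)}x\|^2$ with $d^{(m)}$ null.

Errors are stable under left multiplication by $V$ and by $s_m$. For the latter, split multiplication by $s_m$ into its creation and annihilation parts. Since $\sum\theta_\alpha^2=1$, it has norm at most $2\sqrt{k+1}$ on $L^2(N)$-valued polynomials of degree at most $k$. Hence $\mathbb E(s_mZ)^*(s_mZ)\le4(k+1)\mathbb EZ^*Z$ when $Z$ has degree at most $k$.

We claim that $(H_z)_m-F_z$ is an error. Put $\Psi(b)=\sum\theta_\alpha b\theta_\alpha$. By (6), (G1) and (G2),
$$\|\Psi(b)-\tau(b)1\|_2\le\rho^m\|b\|_2,\qquad\sum_\alpha|\tau(\theta_\alpha b)|^2\le\rho^m\|b\|_2^2.\tag{9}$$
The product formula gives $s_mF_z=F_{(1,z)}+\sum_{j=1}^kG_j$, where $G_j$ is the Wick sum with coefficients
$$\Psi(z_k\theta_{\alpha_k}\cdots\theta_{\alpha_{j+1}}z_j)\ z_{j-1}\theta_{\alpha_{j-1}}\cdots z_1\theta_{\alpha_1}.$$
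This column has norm at most one, by the Kadison–Schwarz inequality. For $j<k$, (9) bounds its squared $L^2$ norm by $\rho^{2m}+\rho^m$, so $G_j$ is an error. For $j=k$, the difference $G_k-\tau(z_k)F_{z^-}=(\Psi(z_k)-\tau(z_k))F_{z^-}$ is an error, again by (9). The claim follows by induction.

Now write $P=\sum\lambda_zH_z$. Then $P_m-\sum\lambda_zF_z$ is an error, and $\mathbb E\|F_zx\|^2\le C\|x\|^2$. With Lemma 8, this shows that
$$\mathbb E\,\big|\,\|P_mx\|^2-\|P\|_2^2\|x\|^2\big|$$
is negligible. The expression inside the absolute value is a polynomial of bounded degree, so its $L^{q/2}$ norm is also negligible. Finally, $|a-b|^2\le|a^2-b^2|$ for $a,b\ge0$. ∎

## 5. Proof of Proposition 4

By Lemma 2 we may replace $M$ by its ultrapower. Then Popa's theorem and Lemma 3 apply. Put $N=M_h(M)$.

By the Russo–Dye theorem it suffices to treat unitaries. Replacing a unitary $a$ by $\begin{pmatrix}0&a\\a^*&0\end{pmatrix}$ reduces us to a selfadjoint unitary $V\in N$ with $\tau(V)=0$. Fix $\xi\in X^h$. We shall prove
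$$\|V\xi\|\le2\kappa^6\|\xi\|.\tag{10}$$

### Step 1. The alphabet

Let $B\subset M$ be the von Neumann algebra generated by the entries of $V$. Choose a finite symmetric set of unitaries of $B$ that contains $1$ and whose span contains those entries. Adjoin $W_1^{\pm1},W_2^{\pm1}$, where $W_1,W_2$ are free Haar unitaries, free from $B$. Call the resulting set $\mathcal S_0$.

Let $\mathcal G$ be a finite irreducible subgroup of $U(h)$, and put $\mathcal S=(g\otimes v)_{g\in\mathcal G,\,v\in\mathcal S_0}$. Then $V\in\operatorname{span}\mathcal S$. We verify (G1) and (G2) with
$$\rho=1-\frac4{|\mathcal S_0|}\Big(1-\frac{\sqrt3}2\Big).$$
We use Kesten's theorem [K]: the simple random walk operator on $\mathbb F_2=\langle W_1,W_2\rangle$ has norm $\sqrt3/2$.

Conjugation by $\mathbb F_2$ permutes a reduced word basis of $L^2(B*L(\mathbb F_2))\ominus\mathbb C1$, with trivial or cyclic stabilizers. This representation is therefore weakly contained in the regular one. So the average of the conjugations by $\mathcal S_0$ has norm at most $\rho$ on that space. Averaging over $\mathcal G$ gives the normalized trace on $M_h$. This proves (G1).

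Give each word a degree in $\mathbb F_2$ by deleting all factors from $B$ and $\mathcal G$. Since $B*L(\mathbb F_2)=(\ast_{t\in\mathbb F_2}\,tBt^{-1})\rtimes\mathbb F_2$, words of different degrees are orthogonal in $L^2$. A random word of length $t$ has any given degree with probability at most $\rho^t$. Cauchy–Schwarz within each degree proves (G2).

### Step 2. A stationary square function

For $\zeta\in X^h$, define
$$|\zeta|_T=\Big(\frac1T\sum_{0\le|w|<T}|y_w\zeta|^2\Big)^{1/2}\in E.$$
Scalar unitary matrices do not change square functions. So $|\zeta|_T=|(a_k\zeta)_k|$ for some $a_k\in M$ with $\sum a_k^*a_k=1$. Put
$$|\zeta|_*=(|\zeta|_T)_T\in E^{\mathcal U},\qquad\|\zeta\|_*=\big\|\,|\zeta|_*\big\|.$$
The two inequalities of Lemma 3 give
$$\kappa^{-1}\|\zeta\|\le\|\zeta\|_*\le\kappa\|\zeta\|.\tag{11}$$
The upper bound also holds for finite families of vectors $\zeta$.

By telescoping, $(\sum_{|w|=1}|y_w\zeta|_T^2)^{1/2}$ and $|\zeta|_T$ differ in norm by at most $(1+\kappa)T^{-1/2}\|\zeta\|$. Hence
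$$\Big(\sum_{|w|=1}|y_w\zeta|_*^2\Big)^{1/2}=|\zeta|_*.\tag{12}$$
In particular, for $\zeta\in\mathcal A\xi$, the element $|\zeta|_*$ lies in the ideal generated by $|\xi|_*$. Identify this ideal with $C(\Omega)$.

Homogeneous functional calculus commutes with lattice homomorphisms. So for each $\omega\in\Omega$, the seminorm $\zeta\mapsto|\zeta|_*(\omega)$ on $\mathcal A\xi$ satisfies the parallelogram law. By (12), its Hausdorff completion is a stationary module.

### Step 3. Asymptotic norms of polynomials

First, $\|d^{(m)}\eta\|\to0$ for every null sequence and every $\eta\in X^h$. To see this, put $|d|=(\sum d_\beta^*d_\beta)^{1/2}$, and write $d_\beta=c_\beta|d|$ with $\sum c_\beta^*c_\beta\le1$. Viewed over $M$, the family $(c_\beta)$ is a matrix with $h$ contractive columns. Lemma 3 gives $\|d\eta\|\le h\kappa\|\,|d|\eta\|$. This tends to zero along a null sequence, by continuity of $u$.

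Let $P\in\mathcal P_0$ and $\eta\in\{\xi,V\xi\}$. The null sequence in Proposition 5 does not depend on the module. Applying the proposition at every $\omega$ gives the lattice inequality
$$\Big(\mathbb E\,\big|\,|P_m\eta|_*-\|P\|_2|\eta|_*\big|^q\Big)^{1/q}\le\sqrt\delta\,|\eta|_*+\Big(\sum_\beta|d_\beta^{(m)}\eta|_*^2\Big)^{1/2}.$$
By $q$-concavity of $E^{\mathcal U}$,
$$\Big(\mathbb E\,\big|\,\|P_m\eta\|_*-\|P\|_2\|\eta\|_*\big|^q\Big)^{1/q}\le c\big(\sqrt\delta\,\|\eta\|_*+\kappa\|d^{(m)}\eta\|\big).$$
Let $m\to\infty$ and then $\delta\to0$. We obtain, in probability,
$$\|P_m\xi\|_*\longrightarrow\begin{cases}\|P\|_2\,\|\xi\|_*&(P\in\mathcal P_0),\\ \|P\|_2\,\|V\xi\|_*&(P\in\mathcal P_0V).\end{cases}\tag{13}$$

Put $\Lambda=\|\xi\|_*+\|V\xi\|_*$. Decomposing an arbitrary $P\in\mathcal P$ gives
$$\|P_m\xi\|_*\le\Lambda\|P\|_2+o(1),\qquad\|P_m\|_2\le\sqrt2\,\|P\|_2+o(1),\tag{14}$$
where $o(1)\to0$ in probability. For the second inequality, apply Proposition 5 to the vectors $1$ and $V$ of the stationary module $L^2(N)$.

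### Step 4. A small element linking $\mathcal P_0$ to $\mathcal P_0V$

Fix $\varepsilon>0$. We claim that there are $a\in\mathcal P_0$, $a'\in\mathcal P_0V$ and $b\in\mathcal P$ with
$$\|a\|_2=\|a'\|_2=1,\qquad\|b\|\le1,\qquad\|b\|_2^2<\frac{\varepsilon^2}{4h},\qquad\|ba-a'\|_2<\varepsilon.\tag{15}$$

In the von Neumann algebra generated by $\mathcal P$, the element $U=\operatorname{sgn}(s)V$ is a Haar unitary. Its negative powers lie in the $L^2$ closure of $\mathcal P_0$. Its positive powers lie in the $L^2$ closure of $\mathcal P_0V$.

Choose an arc $I$ centred at $1$, of normalized measure less than $\varepsilon^2/(4h)$. Put
$$a_0=r^{-1/2}\sum_{j=1}^rU^{-j},\qquad a_0'=U^{r+1}a_0=r^{-1/2}\sum_{j=1}^rU^j,\qquad b_0=U^{r+1}1_I(U).$$
Then $\|b_0a_0-a'_0\|_2^2$ is the mass of the Fejér kernel outside $I$. It is less than $\varepsilon^2$ for large $r$.

Approximate $a_0,a_0'$ in $L^2$ by unit vectors of $\mathcal P_0$ and $\mathcal P_0V$. Then approximate $b_0$ strongly by contractions of $\mathcal P$, using Kaplansky's theorem. This proves (15).

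### Step 5. Conclusion

There is a finite $K$, depending on $h$ but not on $\varepsilon$ or $m$, such that $\|y\zeta\|_*\le K\|y\|\|\zeta\|_*$ for all $y\in N$. If the support of $y$ has trace at most $1/h$, Lemma 3 and (11) allow us to replace $K$ by $\kappa^4$.

Let $e_0,e_1,e_2$ be the spectral projections of $b_m^*b_m$ for $[0,\varepsilon^2]$, $(\varepsilon^2,4]$ and $(4,\infty)$; we may assume $\varepsilon<1$. Fix an integer $j\ge1$. The three pieces of $b_m$ behave as follows.

- We have $\|b_me_0\|\le\varepsilon$.
- We have $\|b_me_1\|\le2$. By (14) and (15), with probability tending to one, $\tau(e_1)\le\varepsilon^{-2}\|b_m\|_2^2\le1/h$.
- We have $b_me_2=y\,(b_m^*b_m)^j$ for some $y\in N$ with $\|y\|\le2^{1-2j}$.

Thus, with probability tending to one,
$$\|a'_m\xi\|_*\le\|(a'-ba)_m\xi\|_*+(K\varepsilon+2\kappa^4)\|a_m\xi\|_*+K2^{1-2j}\,\|((b^*b)^ja)_m\xi\|_*.$$
Let $m\to\infty$. By (13), (14), (15) and $\|(b^*b)^ja\|_2\le1$,
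$$\|V\xi\|_*\le\varepsilon\Lambda+(K\varepsilon+2\kappa^4)\|\xi\|_*+K2^{1-2j}\Lambda.$$
Now let $j\to\infty$ and $\varepsilon\to0$. This gives $\|V\xi\|_*\le2\kappa^4\|\xi\|_*$, and (11) gives (10). Proposition 4 and Theorem B are proved. ∎

## 6. Consequences

**Proof of Corollary C.** By Theorem B, the image under $u$ of the unit ball is $R$-bounded. We use the theorem of Le Merdy and Simard [LS, Theorem 2.1]: for an $R$-bounded set $\mathcal T\subset B(L^p(\mu))$, there is a density $g>0$ such that the operators $g^{-1/p}Tg^{1/p}$, $T\in\mathcal T$, are uniformly bounded in the $L^2(g\,d\mu)$ norm on $L^p(g\,d\mu)\cap L^2(g\,d\mu)$.

This intersection is invariant and dense, so we obtain a representation on $L^2(g\,d\mu)$. By Theorem B it is completely bounded. By Haagerup's theorem [H] it is therefore similar to a $*$-representation. ∎

**Corollary D.** *A Banach lattice $E$ has finite cotype if and only if every representation of every C\*-algebra on $E$ is matricially $R$-bounded.*

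*Proof.* One direction is Theorem B. For the other, consider the scalar representation of $\mathbb C$. Apply matricial $R$-boundedness to the isometries $e_j\mapsto e_j\otimes r^{-1/2}(1,\dots,1)$, and let $r\to\infty$. By the central limit theorem, Gaussian sums in $E$ are dominated by Rademacher sums. Hence $E$ does not contain the spaces $\ell_n^\infty$ uniformly, and it has finite cotype [LT, §1.f]. ∎
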